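# A single exponential relaxation order for real tensor eigenvalues, via Hilbert's 17th problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nie and Zhang proved that their semidefinite relaxations for the real Z- and H-eigenvalues of a nonsymmetric tensor are exact at some unspecified order when the real spectrum is finite. We prove that order $m^{O(n^6)}$ suffices for every such tensor of order $m$ and dimension $n$. At the same order, the relaxations decide whether a closed interval contains an eigenvalue, even when the spectrum is infinite. The main step is a degree bound $(2^nd)^{O(n^4)}$ for Hilbert's 17th problem. The best previous general bound was a tower of five exponentials.

## 1. Introduction

### 1.1 The relaxations

Let $\mathcal A$ be a real tensor of order $m\ge2$ and dimension $n\ge2$, not necessarily symmetric. Write
$$(\mathcal Ax^{m-1})_i=\sum \mathcal A_{ii_2\dots i_m}x_{i_2}\cdots x_{i_m},\qquad x^{[r]}=(x_1^r,\dots,x_n^r),$$
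and let $\mathbb R[x]_k$ denote the polynomials of degree at most $k$. Following Nie and Zhang [NZ], define $f$ and $h$ as follows.

* **Z-eigenvalues:** $m_0=2$, $f=x^T\mathcal Ax^{m-1}$, and $h=(\mathcal Ax^{m-1}-fx,\ \sum x_i^2-1)$.
* **H-eigenvalues:** $m_0=2\lceil (m-1)/2\rceil$, $f=(x^{[m_0-m+1]})^T\mathcal Ax^{m-1}$, and $h=(\mathcal Ax^{m-1}-fx^{[m-1]},\ \sum x_i^{m_0}-1)$.

The real zeros of $h$ are the normalized real eigenvectors. Their image under $f$ is the real spectrum $\Lambda$.

For an interval $\mathcal I$ equal to $\mathbb R$, $[a,\infty)$, $(-\infty,a']$ or $[a,a']$, let $g$ be $1$, $f-a$, $a'-f$ or $(f-a)(a'-f)$, respectively. The relaxations of order $k$ are:

* $(\mathrm{Mom}_k)$: minimize $L(f)$ over linear functionals $L$ on $\mathbb R[x]_{2k}$ such that $L(1)=1$, $L(u^2)\ge0$, $L(gu^2)\ge0$ and $L(h_iu^2)=0$, whenever the argument has degree at most $2k$.
* $(\mathrm{Sos}_k)$: find the supremum of the $\gamma$ with $f-\gamma\in\mathcal C_k$. Here $\mathcal C_k$ consists of all sums of terms $u^2$, $gu^2$, $h_iv$ of degree at most $2k$.

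The moment matrix $M_t(L)$ is the matrix of the form $L(uv)$ on $\mathbb R[x]_t$.

### 1.2 Previous results

Nie and Zhang [NZ, Theorems 3.1, 3.3, 4.2, 4.3] prove the three conclusions of Theorem A below, for $\mathcal I=\mathbb R$ and $\mathcal I=[a,\infty)$, for all sufficiently large $k$. They give no bound on $k$. Later general results on finite convergence and flat truncation include [BM, HNY].

Small explicit orders are known for classes of systems with finitely many *complex* solutions (Laurent [La], Hua and Qu [HQ]). A finite real spectrum does not imply that hypothesis. The optimal convergence rates announced in [B+] have constants depending on the instance, and do not give exactness.

Without extra hypotheses, the best tool known to me is the effective Positivstellensatz of Lombardi, Perrucci and Roy [LPR]. Inserted in the proofs of [NZ], it gives an order of tower type. For Hilbert's 17th problem in degree $d$ and $n$ variables, the bound of [LPR] is
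$$2^{2^{2^{d^{4^n}}}}.$$

### 1.3 New results

Throughout, $C$ and all constants implied by $O(\cdot)$ are absolute.

**Theorem A.** *There is a constant $C$ such that the following hold for every $k\ge m^{Cn^6}$, every tensor $\mathcal A$, every interval $\mathcal I$ as above, and both kinds of eigenvalue.*

1. *$(\mathrm{Mom}_k)$ is feasible if and only if $\Lambda\cap\mathcal I\neq\emptyset$. If $\Lambda\cap\mathcal I=\emptyset$, then $-1\in\mathcal C_k$.*
2. *If $\Lambda\cap\mathcal I$ is finite and nonempty, both relaxations have the value $\lambda_1=\min(\Lambda\cap\mathcal I)$.*
3. *If moreover $\lambda_1$ has finitely many normalized real eigenvectors, every minimizer $L$ of $(\mathrm{Mom}_k)$ satisfies $\operatorname{rank}M_b(L)=\operatorname{rank}M_{b+m}(L)$, where $b=(4m)^n$.*

Part 3 implies the rank test of [NZ], whose gap is at most $m$. The order does not depend on the entries of $\mathcal A$, and it is polynomial in $m$ for fixed $n$.

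The order is also independent of $\mathcal I$, so it describes infinite spectra exactly. Namely, $\lambda\in\Lambda$ if and only if the relaxation for $[\lambda,\lambda]$ is feasible, and $\min\Lambda$ is the least $a'$ for which the relaxation for $(-\infty,a']$ is feasible.

Theorem A rests on the following result.

**Theorem B.** *There is an integer $C$ with the following property. Let $n\ge1$ and $d\ge2$, and let $g\in\mathbb R[x_1,\dots,x_n]_d$ be nonnegative on $\mathbb R^n$. Then*
$$g\sum q_i^2=\sum p_i^2$$
*for polynomials $p_i,q_i$ of degree at most $\mathsf K(n,d):=(2^nd)^{Cn^4}$, with the $q_i$ not all zero.*

I do not claim that these bounds are optimal or practical. The lower bound of [BGP] for Hilbert's problem is linear in $n$. Single exponential *symbolic* algorithms for computing $\Lambda$ were already available [BPR]. Unlike [LPR], Theorem B does not control the zeros of the denominator.

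### 1.4 Method and tools

If no certificate of degree $k$ exists, duality gives a linear functional that is positive on squares. We study normalized signatures of its localizing matrices. These are almost invariant under polynomial changes of basis, and their errors add along an argument.

Section 4 shows that the trace form of a polynomial having a root cannot have negligible signature. Section 5 shows that the trace form of a fibre is negligible when the critical locus has a certificate. Induction on dimension then gives Theorem B.

Several ingredients are classical. Hermite forms and Thom's lemma are also used in [LPR]. Lemma 7 is a quantitative form of reciprocity for quadratic forms on curves [GHKS]. The induction imitates the critical point method [BPR].

Beyond elementary algebra and convexity, we use three published theorems.

* **Forster [F].** If a real $a\times b$ matrix has no zero entry and has sign matrix $\Sigma$, its rank is at least $\sqrt{ab}/\|\Sigma\|_{\rm op}$.
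* **Bertini [J, Théorème 6.3].** A general hyperplane section of an integral complex affine variety of dimension at least 2 is integral.
* **Milnor [M].** A subset of $\mathbb R^n$ defined by equations of degree at most $\delta$ has at most $\delta(2\delta-1)^{n-1}$ connected components.

Sections 2–7 do not involve tensors, and we reuse the letters $f,g,h$ there.

## 2. Normalized signatures

Let $B=\mathbb R[x_1,\dots,x_n]/\mathfrak p$ be a domain, and let $B_k$ be the image of $\mathbb R[x]_k$. The degree of $b\in B$ is the least $k$ with $b\in B_k$. The degree of a matrix is the largest degree of an entry.

Fix $k\ge1$ and put $\eta=2n/k$. For every integer $e\ge 0$,
$$\dim B_k-\dim B_{k-e}\le \tfrac12e\eta\dim B_k.\tag{1}$$

To see this, note that $H(l)=\dim B_l$ counts the standard monomials of degree at most $l$ for a graded order. Divisors of standard monomials are standard. Consider triples $(x^\alpha,i,a)$ with $x^\alpha$ standard, $|\alpha|=l$ and $1\le a\le\alpha_i$. The map sending such a triple to $(x^\alpha/x_i^a,i)$ is injective. Hence $l(H(l)-H(l-1))\le nH(l-1)$. For $e\le k$ this gives
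$$\frac{H(k-e)}{H(k)}\ge\prod_{l=k-e+1}^k\frac l{l+n}=\prod_{i=1}^n\Big(1-\frac e{k+i}\Big)\ge1-\frac{ne}k .$$
For $e>k$ we set $B_{k-e}=0$, and (1) is trivial.

For an $\mathbb R$-linear map $L:B\to\mathbb R$ and a symmetric $s\times s$ matrix $Q$ over $B$, define
$$\sigma_L(Q)=\frac{\text{signature of }u\mapsto L(u^TQu)\text{ on }B_k^s}{\dim B_k}.$$
The signature is the number of positive eigenvalues minus the number of negative ones. No positivity is assumed of $L$. We write $\sigma(Q)$ for the function $L\mapsto\sigma_L(Q)$, and $\|\cdot\|$ for the supremum norm over **all** $L$.

The function $\sigma$ is additive on direct sums, and $\sigma(-Q)=-\sigma(Q)$. If $Q$ is a real matrix, then $\sigma(Q)=\operatorname{sig}(Q)\,\sigma(1)$. Also
$$\sigma_L(wQ)=\sigma_{L(w\,\cdot)}(Q)\qquad(w\in B).$$
So a bound in $\|\cdot\|$ remains valid when all matrices in it are multiplied by the same $w$.

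**Lemma 1.** *If $P$ is an $s\times s$ matrix of degree at most $e$ with $\det P\ne0$, then $\|\sigma(P^TQP)-\sigma(Q)\|\le se\eta$.*

*Proof.* The injection $u\mapsto Pu$ identifies the form of $P^TQP$ on $B_{k-e}^s$ with the form of $Q$ on $PB_{k-e}^s\subseteq B_k^s$. By (1), both subspaces have codimension at most $\frac12se\eta\dim B_k$. Restriction to a subspace of codimension $c$ changes a signature by at most $c$. ∎

**Lemma 2.** *Let $P_0,\dots,P_l$ be commuting $s\times s$ matrices of degree at most $e$. Suppose that $P_i^TQ=QP_i$ for all $i$, that $\sum P_i^2=0$, and that $\det P_0\neq0$. Then $\|\sigma(Q)\|\le se\eta$.*

*Proof.* Take pairwise anticommuting real symmetric matrices $\gamma_1,\dots,\gamma_l$ with $\gamma_i^2=I$, of some size $r$ (the usual Clifford matrices). Put $P=\sum_{i\ge1}\gamma_i\otimes P_i$. Then $P^2=-I\otimes P_0^2$. Hence $\det P\neq0$ and
$$P^T(I\otimes Q)P=(I\otimes Q)P^2=-I\otimes P_0^TQP_0 .$$
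Two applications of Lemma 1 give $\|2r\sigma(Q)\|\le 2rse\eta$. ∎

**Monic algebras.** Give $\sum b_\alpha z^\alpha\in B[z_1,\dots,z_p]$ the total degree $\max(\deg b_\alpha+|\alpha|)$. Call $E=B[z]/(f_1,\dots,f_p)$ *monic* if each $f_i$ has total degree $d_i\ge 1$ and leading term $z_i^{d_i}$, for a fixed monomial order in $z$. We allow $p=0$.

By Buchberger's criterion, $E$ is free over $B$ of rank $\nu=\prod d_i$, with basis $\{z^\alpha:\alpha_i<d_i\}$. These monomials have degree less than $\nu$. Reduction to normal form does not increase total degree. So multiplication by $u$ has a matrix of degree at most $\deg u+\nu$, and $\deg\operatorname{Tr}(u)\le\deg u$. Call $u$ *regular* if this matrix has nonzero determinant.

For a $B$-linear map $\tau:E\to B$, put $[u]_\tau=(\tau(uz^{\alpha+\beta}))_{\alpha,\beta}$. For regular $a$, Lemma 1 gives
$$\|\sigma([a^2u]_\tau)-\sigma([u]_\tau)\|\le\nu(\deg a+\nu)\eta.\tag2$$

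Suppose the $f_i$ have $\nu$ distinct common zeros over the algebraic closure of $\operatorname{Frac}B$. Then an element of $E$ is determined by its values at these points, and its trace is the sum of those values. It is regular exactly when no value is zero.

## 3. Few sign patterns survive

Let $E$ be monic of rank $\nu$, and let $g_1,\dots,g_M\in E$ be regular. Fix an integer $e\ge\max(2,M,\nu,\sum\deg g_i)$. Write $[i]=\{1,\dots,i\}$, $g_S=\prod_{i\in S}g_i$ and $\varepsilon_S=\prod_{i\in S}\varepsilon_i$.

A pattern $\varepsilon\in\{\pm1\}^i$, with $0\le i\le M$, is *refuted* if
$$\sum_{S\subseteq[i]}a_S^2\,\varepsilon_Sg_S=0$$
for some $a_S\in E$ of degree at most $e$, at least one of which is regular. Extensions of refuted patterns are refuted. Let $\mathcal E$ be the set of unrefuted patterns of length $M$.

The next lemma is an analogue, for certificates, of Warren's bound on the number of sign patterns.

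**Lemma 3.** *We have $|\mathcal E|\le e^{6n}$. Moreover, let $\tau:E\to B$ be $B$-linear, and put $\mu_\varepsilon=2^{-M}\sum_{U\subseteq[M]}\varepsilon_U\,\sigma([g_U]_\tau)$. Then for every $S\subseteq[M]$,*
$$\Big\|\sigma([g_S]_\tau)-\sum_{\varepsilon\in\mathcal E}\varepsilon_S\,\mu_\varepsilon\Big\|\le e^{12n}\eta .$$

*Proof.* The real span of the $g_S$ has dimension at most $\nu(e+1)^n\le e^{3n}$. Suppose there are $R>0$ unrefuted patterns of length $i$. For each of them, $0$ is not in the convex hull of the elements $\varepsilon_Sg_S$, $S\subseteq[i]$. So some real linear functional $\ell_\varepsilon$ is positive on all these elements.

The $R\times2^i$ matrix $(\ell_\varepsilon(g_S))$ has rank at most $e^{3n}$. Its sign matrix $(\varepsilon_S)$ has orthogonal rows of length $2^{i/2}$, and hence operator norm $2^{i/2}$. Forster's theorem gives $\sqrt R\le e^{3n}$.

Fourier inversion gives $\sigma([g_S]_\tau)=\sum_{\varepsilon\in\{\pm1\}^M}\varepsilon_S\mu_\varepsilon$. Group the refuted patterns by their shortest refuted prefix. By the count above, there are at most $2e^{6n+1}$ groups. The group with prefix $\varepsilon'$ of length $i$ contributes $\pm2^{-i}\sigma(Q)$, where
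$$Q=\bigoplus_{U\subseteq[i]}[w\,\varepsilon'_Ug_U]_\tau,\qquad w=g_{S\setminus[i]}.$$

Consider the algebra $E[\zeta_1,\dots,\zeta_i]/(\zeta_j^2-\varepsilon_j'g_j)$, with $B$-basis $z^\alpha\zeta_U$. The matrix $Q$ represents the form
$$(u,v)\mapsto\tau\big(w\cdot\text{coefficient of }\zeta_\emptyset\text{ in }uv\big).$$
All multiplication operators are self-adjoint for this form.

Let $(a_U)$ be a refutation of $\varepsilon'$. The elements $a_U\zeta_U$ have squares summing to zero. Their multiplication matrices have degree at most $2e+\nu\le3e$, and one of them is nonsingular. Lemma 2 gives $2^{-i}\|\sigma(Q)\|\le3e^2\eta$. The total error is at most $6e^{6n+3}\eta\le e^{12n}\eta$. ∎

## 4. The trace form detects a root

We first give an algebraic form of Thom's lemma, in the spirit of Lombardi's generalized Taylor formulas.

**Lemma 4.** *For $D\ge2$ there are positive rationals $c_S$, $S\subseteq[D-1]$, with the following property. Let $\pi$ have degree $D$ over a field of characteristic zero. Let $\theta\ne\theta'$ be roots of $\pi$, with $\pi^{(j)}(\theta)\neq0$ for $1\le j<D$. Put $r_j=\pi^{(j)}(\theta')/\pi^{(j)}(\theta)$. Then $\sum_Sc_S\prod_{j\in S}r_j=0$.*

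*Proof.* Let $q(z)=\pi(\theta+z(\theta'-\theta))$, so that $q^{(j)}(1)=r_jq^{(j)}(0)$. Using formal integration, define
$$w_D=1,\qquad w_j(z)=r_j\int_0^zw_{j+1}+\int_z^1w_{j+1}.$$
The polynomial $w_D$ is a scalar multiple of $q^{(D)}$. If $w_{j+1}=aq^{(j+1)}$, then $w_j=a(r_j-1)q^{(j)}$. Thus $w_1$ is a scalar multiple of $q'$, and $\int_0^1w_1=0$.

Expand this integral in the $r_j$. Each coefficient $c_S$ is the volume of a nonempty open subset of the unit cube, so it is positive. ∎

**Proposition 5.** *There is an absolute constant $c$ with the following property. Let $\pi\in B[t]$ be monic, with $t$-degree and total degree both equal to $D\ge3$. Suppose that $\pi$ has a root $\theta_0\in B_1$, and that $\pi$ is coprime over $\operatorname{Frac}B$ to each of $\pi',\dots,\pi^{(D-1)}$. Let $N=[1]_{\operatorname{Tr}}$ be the trace form of $B[t]/(\pi)$.*

*If $k\ge D^{cn^2}$ and $\sigma_L(1)=1$, then some nonzero $w\in B$ satisfies*
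$$\deg w\le D^{cn},\qquad|\sigma_L(wN)|\ge D^{-cn^2}.$$

*Proof.* Write $\alpha\approx\beta$ for $\|\alpha-\beta\|\le D^{O(n)}\eta$. Implied constants do not depend on $c$. Put
$$\nu=D-1,\qquad\pi_1=\frac{\pi}{t-\theta_0},\qquad\delta(t,t')=\frac{\pi_1(t')-\pi_1(t)}{t'-t}.$$
The algebras $E_1=B[t]/(\pi_1)$ and $E_2=B[t,t']/(\pi_1(t),\delta)$ are monic. Their points are, respectively, the roots of $\pi_1$ and the ordered pairs of distinct roots of $\pi_1$.

For $u\in E_1$ write $T(u)=[u]_{\operatorname{Tr}}$. Define
$$q_S=\prod_{j\in S}\pi^{(j)},\qquad\rho_j=\pi^{(j)}(t)\,\pi^{(j)}(t')\qquad(S\subseteq[\nu],\ j\in[\nu]).$$
These elements are regular in $E_1$ and $E_2$, respectively.

*Step 1: two decompositions.* The elements $\pi_1$ and $(t-\theta_0)t^a$, $0\le a<\nu$, form a basis of $B[t]/(\pi)$ over $\operatorname{Frac}B$. In this basis the trace form is $(\pi_1(\theta_0)^2)\oplus T((t-\theta_0)^2)$. Lemma 1 and (2) give
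$$\sigma(N)\approx\sigma(1)+\sigma(T(1)).\tag3$$

The matrix $T(q_S)\otimes T(q_S)$ represents the form $\operatorname{Tr}(\rho_Suv)$ on $E_1\otimes_BE_1$. Consider the two families
$$\delta t^a\quad(0\le a<\nu),\qquad (t'-t)t^at'^b\quad(0\le a<\nu,\ 0\le b<\nu-1).$$
The first gives a basis of the functions supported on pairs of equal roots. The second gives a basis of those supported on pairs of distinct roots. In the combined basis, the form is $T((q_S\pi_1')^2)\oplus[\rho_S]_\tau$, where $\tau(u)=\operatorname{Tr}_{E_2}((t'-t)^2u)$. All sizes and degrees here are $D^{O(1)}$. Hence, uniformly in $S$,
$$\sigma(T(q_S)\otimes T(q_S))\approx\sigma(T(1))+\sigma([\rho_S]_\tau).\tag4$$

*Step 2: cancelling the last term with few sets $S$.* Apply Lemma 3 to $\rho_1,\dots,\rho_\nu\in E_2$, with $e=D^2$. Lemma 4, applied at each point of $E_2$, gives
$$\sum_Sc_S\,q_{[\nu]\setminus S}(t)^2\rho_S=0\quad\text{in }E_2 .$$
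So the pattern $(1,\dots,1)$ is refuted. Every $\varepsilon\in\mathcal E$ therefore satisfies $\sum_S\varepsilon_S=\prod_j(1+\varepsilon_j)=0$.

Thus $0$ lies in the convex hull of the vectors $(\varepsilon_S)_{\varepsilon\in\mathcal E}$, $S\subseteq[\nu]$. By Carathéodory's theorem there are weights $p_S\ge0$ with sum 1, at most $D^{12n}+1$ of them nonzero, such that $\sum_Sp_S\varepsilon_S=0$ for all $\varepsilon\in\mathcal E$. Lemma 3 now gives
$$\sum_Sp_S\,\sigma([\rho_S]_\tau)\approx0.\tag5$$

*Step 3: diagonalization.* Each $T(q_S)$ is nonsingular. After a generic real congruence, its leading principal minors $\Delta_0=1,\Delta_1,\dots,\Delta_\nu$ are nonzero. Indeed, their product is a nonzero polynomial over $\operatorname{Frac}B$ in the entries of the congruence, and $\mathbb R$ is infinite.

Let column $a$ of $P$ be the last column of the adjugate of the leading $a\times a$ block, padded with zeros. Congruence by $P$ gives the diagonal matrix with entries $g_{S,a}=\Delta_{a-1}\Delta_a\ne0$. Both $P$ and these entries have degree $D^{O(1)}$. Apply Lemma 1 to $P\otimes P$ and use (3)–(5). This gives
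$$\sigma(N)\approx\sigma(1)+\sum_Sp_S\sum_{a,b=1}^{\nu}\sigma(g_{S,a}g_{S,b}).\tag6$$

*Step 4: fixing the signs.* List the $g_{S,a}$ with $p_S\ne0$ as $g_1,\dots,g_M$. Apply Lemma 3 to this list, with $E=B$, $\tau=\mathrm{id}$, the empty subset, and a new parameter $e=D^{O(n)}$. For large $c$ we have $e^{12n}\eta\le\frac12$. Since $\sigma_L(1)=1$, some pattern $\varepsilon$ satisfies
$$|\mu_\varepsilon(L)|\ge\tfrac12e^{-6n}.$$

For $U\subseteq[M]$ and $i,j\in[M]$, put $U'=U\triangle\{i\}\triangle\{j\}$. Then $g_Ug_ig_j$ equals $g_{U'}$ times the square of a nonzero element of degree at most $e$. Also $\varepsilon_U=\varepsilon_i\varepsilon_j\varepsilon_{U'}$. By Lemma 1,
$$\Big\|2^{-M}\sum_U\varepsilon_U\,\sigma(g_Ug_ig_j)-\varepsilon_i\varepsilon_j\mu_\varepsilon\Big\|\le e\eta .$$

Multiply the matrices in (6) by $g_U$, and sum over $U$ with coefficients $2^{-M}\varepsilon_U$. We obtain
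$$2^{-M}\sum_U\varepsilon_U\,\sigma(g_UN)\approx\Big(1+\sum_Sp_S\Big(\sum_a\varepsilon_{S,a}\Big)^2\Big)\mu_\varepsilon ,$$
where $\varepsilon_{S,a}$ is the sign that $\varepsilon$ assigns to $g_{S,a}$.

The factor on the right is at least 1. For large $c$, the error is at most $\frac14e^{-6n}$. So $|\sigma_L(g_UN)|\ge\frac14e^{-6n}$ for some $U$. Take $w=g_U$. ∎

## 5. Reciprocity

Call a monic algebra $E=B[z]/(f_1,\dots,f_p)$ *pure* if each $f_i-z_i^{d_i}$ has degree less than $d_i$ in the variables $z$. Put $\omega=\prod z_i^{d_i-1}$ and $\Delta=\sum(d_i-1)$. Let $\operatorname{res}(u)$ be the coefficient of $\omega$ in the normal form of $u$.

Each reduction step lowers the $z$-degree. So $\operatorname{res}$ vanishes on all monomials in $z$ of degree at most $\Delta$, other than $\omega$.

**Lemma 6.** *Let $E$ be pure of rank $\nu$.*

*(a) We have $\|\sigma([1]_{\rm res})-\kappa\,\sigma(1)\|\le\nu^2\eta$, where $\kappa=1$ if all $d_i$ are odd and $\kappa=0$ otherwise.*

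*(b) If $J=\det(\partial f_i/\partial z_l)$, then $[J]_{\rm res}=[1]_{\operatorname{Tr}}$.*

*Proof.* (a) Write $[1]_{\rm res}=H_0+H_1$, where $H_0$ is the permutation matrix of the involution $z^\alpha\mapsto\omega/z^\alpha$. The signature of $H_0$ is the number of fixed points, which is $\kappa$.

The entry $(H_1)_{\alpha\beta}$ vanishes unless $|\alpha|+|\beta|>\Delta$. In that case its degree is at most $|\alpha|+|\beta|-\Delta$. Put $Z=H_0H_1$. Then $Z_{\alpha\beta}$ vanishes unless $|\beta|>|\alpha|$, and has degree at most $|\beta|-|\alpha|$. The same holds for all positive powers of $Z$.

Thus $P=\sum_i\binom{1/2}iZ^i$ is a finite sum, of degree at most $\Delta<\nu$ and determinant 1. Since $Z^TH_0=H_0Z$, we have $P^TH_0P=H_0(I+Z)=[1]_{\rm res}$. Apply Lemma 1.

(b) This is the trace formula of Scheja and Storch [SS]; we recall the proof. Using divided differences, write
$$f_i(z)-f_i(z')=\sum_la_{il}(z,z')(z_l-z_l'),\qquad\Theta=\det(a_{il}).$$
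Then $\Theta(z,z)=J$, and $\Theta-\omega(z')$ has $z'$-degree less than $\Delta$. Cramer's rule gives $u(z)\Theta=u(z')\Theta$ in $E\otimes_BE$ for every $u$.

Write $\Theta=\sum a_i\otimes b_i$ and apply $\operatorname{res}$ in the second factor. This gives $u=\sum a_i\operatorname{res}(b_iu)$. Hence $\operatorname{Tr}(u)=\sum\operatorname{res}(b_iua_i)=\operatorname{res}(Ju)$. ∎

**Lemma 7.** *Let $j\ge0$, and let $E'=B[z_1,\dots,z_j,t]/(f_1,\dots,f_j,F)$ be pure, with degrees $d_1,\dots,d_j,e$ and rank $\nu'$. Suppose $\sum u_i^2=0$ in $E'$, where $u_0$ is regular and all $u_i$ have degree at most $k'$, with $k'\ge1$.*

*Let $y\in B_1$, and let $\operatorname{res}_0$ be the residue functional of the pure algebra $E_0=B[z]/(f_1(z,y),\dots,f_j(z,y))$. If $F(z,y)$ is regular in $E_0$, then*
$$\big\|\sigma([F(z,y)]_{\operatorname{res}_0})-\kappa\,\sigma(1)\big\|\le11\nu'^2k'\eta,$$
*where $\kappa=1$ if $d_1,\dots,d_j,e+1$ are all odd and $\kappa=0$ otherwise.*

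*Proof.* The algebra $E=B[z,t]/(f_1,\dots,f_j,(t-y)F)$ is pure, of rank at most $2\nu'$. In it, consider the two families
$$Fz^\alpha,\qquad(t-y)t^az^\alpha\qquad(\alpha_i<d_i,\ 0\le a<e).$$
The second is a basis of the kernel of the map $E\to E_0$, $t\mapsto y$. The first maps to a linearly independent family in $E_0$. Together they form a basis over $\operatorname{Frac}B$, with a transition matrix of degree at most $2\nu'$.

The two families are orthogonal for $\operatorname{res}(uv)$, because $(t-y)F=0$. We compute the two blocks.

The element $Fu$ depends only on the image of $u$ in $E_0$. Also, $Fz^\alpha$ equals $t^ez^\alpha$ plus terms of lower $(z,t)$-degree. Hence $\operatorname{res}(Fu)=\operatorname{res}_0(u(z,y))$, and the first block is $[F(z,y)]_{\operatorname{res}_0}$.

The functional $\tau(u)=\operatorname{res}((t-y)^2u)$ is well defined on $E'$, and the second block is $[1]_\tau$. Lemma 2, applied to multiplication by the $u_i$, gives $\|\sigma([1]_\tau)\|\le\nu'(k'+\nu')\eta$.

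Finally apply Lemma 1 to the change of basis, and Lemma 6(a) to $E$. Each contributes an error of at most $4\nu'^2\eta$. ∎

## 6. Proof of Theorem B

Let $d_1$ be the even integer with $d<d_1\le d+2$, and put $d_{j+1}=1+\sum_{i\le j}(d_i-1)$. Then $4\le d_j\le2^nd$ for $j\le n$. So
$$d_1\cdots d_n\le D_*:=(2^nd)^n .$$

A *chain* of length $j$, for $0\le j\le n$, is a tuple $f=(f_1,\dots,f_j)$ in $\mathbb R[x]$ such that:

* $\deg(f_i-x_i^{d_i})<d_i$ for each $i$;
* $\mathbb C[x]/(f)$ is a domain if $j<n$.

Its ring $B=\mathbb R[x]/(f)$ is a pure algebra over $A=\mathbb R[x_{j+1},\dots,x_n]$. A *certificate of degree $k$* for the chain is an identity $\sum u_i^2=0$ in $B$, with $u_i\in\mathbb R[x]_k$ and $u_0$ a non-zero-divisor in $B$.

We need two observations about a chain of length $j<n$.

**Extending a chain.** Let $G\in\mathbb R[x]$ have degree less than $d_{j+1}$, and let $\gamma>0$. There are arbitrarily small $\ell\in\mathbb R[x]_1$ such that $(f,F)$ is a chain, where
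$$\gamma F=G+\gamma x_{j+1}^{d_{j+1}}+\ell.\tag7$$
For $j+1=n$, every $\ell$ works. Otherwise, apply Bertini's theorem to the graph of $G+\gamma x_{j+1}^{d_{j+1}}$ over the variety $f=0$. The good $\ell$ contain a nonempty Zariski open set, so some are real and arbitrarily small.

**Using a certificate for the extension.** Suppose the chain $(f,F)$ has a certificate of degree $k'\ge 1$. Form $[F]_{\rm res}$ for the $A$-algebra $B$, and view it as a matrix over $B\supseteq A$. For signatures over the domain $B$,
$$\|\sigma([F]_{\rm res})-\kappa\,\sigma(1)\|\le11D_*^2k'\eta,\qquad\kappa=\begin{cases}1,&j=0,\\0,&j\ge1.\end{cases}\tag8$$

To see this, rename $x_1,\dots,x_j,x_{j+1}$ as $z_1,\dots,z_j,t$ in $f$ and $F$. Apply Lemma 7 over $B$, with $y=x_{j+1}$. Its algebras are
$$E'=B\otimes_{\mathbb R[x_{j+2},\dots,x_n]}\mathbb R[x]/(f,F),\qquad E_0=B\otimes_AB.$$
Both base rings embed in $B$, so regular elements stay regular. The element $F$ is nonzero in $B$, since its normal form contains $x_{j+1}^{d_{j+1}}$, and it is therefore regular. The value of $\kappa$ follows because $d_1$ is even.

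Let $c'$ be a large absolute integer, and put $k_j=D_*^{\,c'n^2(n-j+1)}$.

**Proposition 8.** *Every chain of length $j\ge1$ with $f_1>0$ on $\mathbb R^n$ has a certificate of degree $k_j$.*

*Proof.* We use downward induction on $j$.

For $j=n$, the algebra $B$ is finite-dimensional and all its residue fields are $\mathbb C$. Hensel's lemma gives $u\in B$ with $1+u^2=0$. The normal form of $u$ has degree less than $D_*$.

Let $j<n$ and $k=k_j$, and suppose there is no certificate. Fix a Euclidean norm $|\cdot|$ on $B_k$. Since $B$ is a domain, the compact convex set
$$\Big\{\sum u_i^2:\ u_i\in B_k,\ \sum|u_i|^2=1\Big\}$$
does not contain 0. So some linear $L:B\to\mathbb R$ has $L(u^2)>0$ for all nonzero $u\in B_k$. In particular $\sigma_L(1)=1$.

Let $D=d_1\cdots d_j$, and let $N_0=[1]_{\operatorname{Tr}}$ be the trace form of $B$ over $A$. It is nonsingular and has degree at most $2D$.

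*Lower bound.* Choose a real linear combination $\theta_0$ of $x_1,\dots,x_j$ that generates $\operatorname{Frac}B$ over $\operatorname{Frac}A$. Its characteristic polynomial $\pi\in A[t]$ is irreducible over $\operatorname{Frac}A$, and hence coprime to $\pi',\dots,\pi^{(D-1)}$. Since $\deg\operatorname{Tr}(\theta_0^i)\le i$, Newton's identities show that $\pi$ has total degree $D$.

The trace form of $B[t]/(\pi)$ is $P^TN_0P$, where $P$ expresses $1,\theta_0,\dots,\theta_0^{D-1}$ in the monomial basis. This matrix $P$ is nonsingular and has degree less than $D$. Proposition 5 and Lemma 1 give a nonzero $w\in B$ with
$$\deg w\le D_*^{cn},\qquad|\sigma_L(wN_0)|\ge D_*^{-cn^2}-D_*^2\eta.\tag9$$

*Upper bound.* The Jacobian $J=\det(\partial f_i/\partial x_l)_{i,l\le j}$ has degree less than $d_{j+1}$. By (7) there is a sequence of chains $(f,F)$, with positive scalars $\gamma$, such that $\gamma F\to J$. By Lemma 6(b), $[\gamma F]_{\rm res}\to N_0$. The induction hypothesis and (8) give
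$$|\sigma_L(w[\gamma F]_{\rm res})|\le11D_*^2k_{j+1}\eta .$$

A sufficiently small perturbation changes the signature of a real quadratic form by at most its nullity. So it remains to bound the nullity of $L(w\,u^TN_0u)$ on $B_k^D$.

Put $e=\deg w+2D$, and let $u\in B_{k-e}^D$ lie in the radical of this form. Then $v=wN_0u$ belongs to $B_k^D$ and satisfies $L(v^Tv)=0$. So $v=0$, and hence $u=0$. By (1), the nullity is at most $De\eta\dim B_k$. Consequently
$$|\sigma_L(wN_0)|\le(11D_*^2k_{j+1}+D_*e)\eta.\tag{10}$$

Since $\eta=2n/k_j$, (9) and (10) give
$$D_*^{-cn^2}\le D_*^{O(n)}k_{j+1}/k_j=D_*^{O(n)-c'n^2}.$$
The implied constant does not depend on $c'$, so this is false for large $c'$. ∎

**End of the proof of Theorem B.** Take $B=\mathbb R[x]$ and $k=k_0=(2^nd)^{O(n^4)}$. Suppose the required identity does not exist in degree $k$. Then $\sum p_i^2-g\sum q_i^2=0$, with $p_i,q_i\in B_k$, forces all $p_i$ and $q_i$ to vanish.

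Separation, as above, gives $L$ with $L(u^2)>0$ and $L(gu^2)<0$ for all nonzero $u\in B_k$.

Apply (7) to the empty chain, with $G=g+\gamma(1+|x|^2)$. Choose first $\gamma$ and then $\ell$ small. Then $F>0$ on $\mathbb R^n$ and $\sigma_L(F)=-1$. Proposition 8 and (8) give
$$2=|\sigma_L(F)-\sigma_L(1)|\le22nD_*^2k_1/k_0<2$$
for large $c'$, a contradiction. ∎

## 7. An effective real Nullstellensatz for moment functionals

Say that a linear functional $L$ on $\mathbb R[x]$ *satisfies $(h=0,\ g\ge0)$ to level $K$* if
$$L(u^2)\ge0,\qquad L(gu^2)\ge0,\qquad L(h_iuv)=0\qquad(u,v\in\mathbb R[x]_K).$$
A system of equations alone is the case $g=1$. By Cauchy–Schwarz, $L(u^2)=0$ implies $L(uv)=0$ for such $u,v$.

The next theorem makes effective the relation between moment kernels and real radicals studied in [LLR].

**Theorem C.** *There is a constant $C$ with the following property. Let $d\ge2$ and $h_1,\dots,h_s,g,p\in\mathbb R[x]_d$. Suppose $p$ vanishes on $\{x\in\mathbb R^n:h=0,\ g\ge0\}$. If $L$ satisfies $(h=0,\ g\ge0)$ to level $K\ge(2^nd)^{Cn^5}$, then $L(p^2)=0$.*

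*Proof.* *Step 1: equations with no real solution.* Suppose $h$ has no real zero, and put $k=\mathsf K(n,2d)$. We claim that no $L$ with $L(1)>0$ satisfies $h=0$ to level $k+2d$.

Suppose that one does. Put $Z=\{u\in\mathbb R[x]_k:L(u^2)=0\}$ and $W=\mathbb R[x]_k/Z$. For $\deg a\le2d$, the form $L(auv)$ descends to $W$. For $a=1$ it is positive definite there.

Choose $R>0$ so large that $L((|x|^2-R)u^2)$ is negative definite on $W$. Then choose $\gamma$ so large that
$$G=\gamma\sum h_i^2+|x|^2-R$$
is positive on $\mathbb R^n$. Since $L(h_i^2u^2)=0$, the form $L(Gu^2)$ is negative definite on $W$. Theorem B gives $G\sum q_i^2=\sum p_i^2$, with all $p_i,q_i$ of degree at most $k$ and some $q_i\neq0$.

The $q_i$ might all lie in $Z$, so we perturb. Introduce variables $y=(y_1,\dots,y_n)$ and put
$$\tilde L(v)=\int_{[0,1]^n}L(v(\cdot,y))\,dy .$$
The form $\tilde L(v^2)$ is positive semidefinite on $\mathbb R[x]_k\otimes\mathbb R[y]_k$. The form $\tilde L(G(x+\epsilon y)v^2)$ descends to $W\otimes\mathbb R[y]_k$. It is negative definite there for $\epsilon=0$, and hence for some $\epsilon>0$.

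If $q_i\ne0$, some monomial of top degree in $y$ has a nonzero constant coefficient in $q_i(x+\epsilon y)$. Since $1\notin Z$, this polynomial is nonzero in $W\otimes\mathbb R[y]_k$.

Substitute $x+\epsilon y$ in the identity and apply $\tilde L$. The left side is negative and the right side is nonnegative. This proves the claim.

*Step 2: removing an inequality.* Let $L$ satisfy $(h=0,\ g\ge0)$ to level $dK'$. Take a new variable $z$. For $u\equiv a+bz\pmod{z^2-g}$, with $a,b\in\mathbb R[x]$, define $L'(u)=L(a)$.

This reduction multiplies degrees by at most $d$, and $L'(u^2)=L(a^2)+L(gb^2)$. So $L'$ extends $L$ and satisfies the equations $h=0$, $z^2-g=0$ to level $K'$.

*Step 3: the general case.* By Step 2 we may assume that there are only equations, in $n+1$ variables, and that the level is $\lfloor K/d\rfloor$. Put
$$k_1=2d\big(\mathsf K(n+2,4d)+4d\big),\qquad r=\binom{k_1+n+1}{n+1}\le(2^nd)^{O(n^5)}.$$
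For large $C$, the level is at least $k_1+d(r+2)$.

Suppose $L(p^2)>0$. For $0\le i\le r+1$, the functional $L_i=L(p^{2i}\,\cdot)$ satisfies the equations to level $k_1$. The inequalities $L_i(1)^2\le L_{i-1}(1)L_{i+1}(1)$ show that every $L_i(1)$ is positive.

Let $Z_i=\{u:\deg u\le k_1,\ L_i(u^2)=0\}$. If $u\in Z_i$ and $i\le r$, then $L_{i+1}(u^2)=L(p^iu\cdot p^{i+2}u)=0$. So $Z_0\subseteq\dots\subseteq Z_{r+1}$, inside a space of dimension $r$. Hence $Z_i=Z_{i+1}$ for some $i$.

The semidefinite forms $L_i(u^2)$ and $L_{i+1}(u^2)$ then have the same kernel. So there is $\delta>0$ with $L_{i+1}(u^2)\ge\delta L_i(u^2)$ whenever $\deg u\le k_1$.

Thus $L_i$ satisfies the equations together with $p^2-\delta\ge0$ to level $k_1$. This system has degree at most $2d$ and no real solution. Step 2 followed by Step 1, both with $2d$ in place of $d$, gives a contradiction. ∎

## 8. Proof of Theorem A

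Return to the notation of Section 1.1. We have $\deg f\le m$ and $\deg h_i,\deg g\le2m$. Put
$$X=\{x\in\mathbb R^n:h=0,\ g\ge0\},\qquad b=(4m)^n,\qquad d=4mb.$$
Then $f(X)=\Lambda\cap\mathcal I$. Take $C$ large, so that in particular $k\ge2d\ge nm$.

Let $L$ be feasible for $(\mathrm{Mom}_k)$. Call $u\in\mathbb R[x]_k$ *null* if $L(u^2)=0$. The null polynomials form the kernel of $M_k(L)$.

Any linear extension of $L$ to $\mathbb R[x]$ satisfies $(h=0,\ g\ge0)$ to level $k-m$. Since $(2^nd)^{O(n^5)}=m^{O(n^6)}$, Theorem C gives:
$$\text{every }p\in\mathbb R[x]_d\text{ that vanishes on }X\text{ is null.}\tag{11}$$

**Feasibility.** Evaluation at a point of $X$ is feasible. If $X=\emptyset$, then (11) with $p=1$ contradicts $L(1)=1$.

**The moment value.** Suppose $\Lambda\cap\mathcal I$ is finite and nonempty. By Milnor's bound, $\Lambda$ is a union of at most $b$ intervals or points. Hence $|\Lambda\cap\mathcal I|\le b$.

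We interpolate, as in [NZ]. Choose a real univariate polynomial $s$ of degree less than $b$ with $s(\lambda)=\sqrt{\lambda-\lambda_1}$ on $\Lambda\cap\mathcal I$. By (11), $f-\lambda_1-s(f)^2$ is null. Therefore
$$L(f)=\lambda_1+L(s(f)^2)\ge\lambda_1.\tag{12}$$
Evaluation at an eigenvector for $\lambda_1$ attains equality.

**The rank condition.** Let $L$ be a minimizer. By (12), $s(f)$ is null. Suppose the set $X_1=\{x\in\mathbb R^n:h=0,\ f=\lambda_1\}$ is finite. By Milnor's bound it has at most $b$ points. So for each $u\in\mathbb R[x]_{b+m}$ there is $v\in\mathbb R[x]_b$ with $u=v$ on $X_1$.

Choose a univariate polynomial $r$ of degree less than $b$ with $rs=1$ on $(\Lambda\cap\mathcal I)\setminus\{\lambda_1\}$. Put $w=(u-v)r(f)$. The polynomial
$$u-v-ws(f)=(u-v)\big(1-r(f)s(f)\big)$$
has degree at most $d$ and vanishes on $X$, so it is null.

Also $L((ws(f))^2)=L(s(f)\cdot w^2s(f))=0$, because $\deg(w^2s(f))\le2d\le k$. Hence $u-v$ is null. This proves $\operatorname{rank}M_{b+m}(L)=\operatorname{rank}M_b(L)$.

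**The sum of squares side.** We show that for every $q\in\mathbb R[x]_{2k}\setminus\mathcal C_k$ there is a feasible $L$ with $L(q)\le0$. Separation gives a nonzero $L$ that is nonnegative on $\mathcal C_k$ and has $L(q)\le0$. It suffices to prove $L(1)>0$, since we can then normalize.

Suppose $L(1)=0$. If $u$ is null and $\deg u\le k-2$, then $L((x_iu)^2)=L(u\cdot x_i^2u)=0$. By induction, all of $\mathbb R[x]_{k-1}$ is null.

Since $k\ge nm$, every monomial of degree $k$ has the form $x_i^{m_0/2}u$ for a monomial $u$. The normalizing equation gives $\sum_lL(x_l^{m_0}u^2)=L(u^2)=0$. So this monomial is null too. Thus $L=0$, a contradiction.

If $X=\emptyset$, no $L$ is feasible, and so $-1\in\mathcal C_k$. If $\Lambda\cap\mathcal I$ is finite and nonempty, (12) now shows that $f-\gamma\in\mathcal C_k$ for every $\gamma<\lambda_1$. Evaluation at an eigenvector excludes $\gamma>\lambda_1$. Hence $(\mathrm{Sos}_k)$ has the value $\lambda_1$. ∎
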